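\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\RS}{\mathcal{R}}
\newcommand{\Gal}{\mathrm{Gal}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Galois groups of the Rudin--Shapiro polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11R32, 11R09. Secondary: 11R06, 11S15, 20B15}
\keywords{Rudin--Shapiro polynomial, Galois group, Newton polygon, different, Mahler measure}

\begin{abstract}
We determine the Galois group of the $n$th Rudin--Shapiro polynomial for all sufficiently large $n$: It is the full symmetric group on the irrational zeros. If arbitrary signs are inserted into the defining recursion, the group still contains the alternating group. The proof plays wild ramification at $2$ against the small Mahler measure of these polynomials. As a consequence, we find all multiplicative relations among their zeros.
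\end{abstract}

\maketitle

\section{Introduction}

The Rudin--Shapiro polynomials \cite{shapiro,golay,rudin} are defined by $P_0=Q_0=1$ and
\[P_{k+1}=P_k+z^{2^k}Q_k,\qquad Q_{k+1}=P_k-z^{2^k}Q_k.\]
The polynomial $P_n$ has degree $2^n-1$, and its coefficients are $\pm1$. Its values on the unit circle are by now well understood, see \cite{rodgers}. Far less is known about its \textit{zeros}. Their study goes back to Brillhart and Carlitz \cite{bc,brillhart}, and to Brillhart, Lomont, and Morton \cite{blm}, who showed that no root of unity other than $\pm1$ is a zero. Erd\'elyi \cite{erdelyi} proved that only $o(2^n)$ zeros lie on the unit circle. Questions of this kind are governed by the Galois group of $P_n$, and we know of no published determination of this group for infinitely many $n$.

One expects the group to be as large as possible. For \textit{random} polynomials with bounded coefficients, there are theorems to this effect by Bary-Soroker and Kozma \cite{bk}, by Breuillard and Varj\'u \cite{bv} under a Riemann hypothesis, and by Bary-Soroker, Koukoulopoulos, and Kozma \cite{bkk}; see also \cite{bbk}. They say nothing about a given polynomial. For an \textit{explicit} family, the usual approach is to find a transposition or a cycle of prime length in an inertia group, as Osada did for trinomials \cite{osada}. No such element is in sight for $P_n$. For the other classical family with coefficients $\pm1$, the Fekete polynomials, the corresponding statement is a conjecture of Min\'a\v{c}, Nguyen, and T\^an \cite{mnt}.

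For odd $n$, we have $P_n(-1)=0$. So put $d=2^n-1$ when $n$ is even, and $d=2^n-2$ when $n$ is odd. Our result is the following.

\begin{theorem}\label{intro}
There is an absolute constant $n_0$ so that the following hold for $n\geq n_0$.
\begin{enumerate}
\item The Galois group of $P_n$ over $\Q$, and that of $Q_n$, is the symmetric group $S_d$.
\item If $z^{2^k}$ is replaced by $\epsilon_kz^{2^k}$ in the recursion, for any signs $\epsilon_k=\pm1$, then the Galois group of the resulting polynomial is $A_d$ or $S_d$.
\end{enumerate}
\end{theorem}

The polynomials in the second statement are the ones attached to paperfolding sequences by Mend\`es France and Tenenbaum \cite{mt}.

\begin{remark}
Some restriction on $n$ is necessary. We have
\[P_3=(1+z)\left(1+z^2(1-z+z^2)^2\right),\]
and the sextic factor splits into two cubics over $\Q(i)$. We do not compute $n_0$, and the value our proof would give is very large. The proof depends on the classification of finite simple groups.
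\end{remark}

\textbf{Part 1} is local. We write $P_n$ as an entry of a product of $2\times2$ matrices whose determinants are $2$ times a monomial, up to sign. This shows that over $\Q_2$, the irrational zeros fall into totally ramified orbits of sizes $3\cdot2^{n-2},3\cdot2^{n-4},\dots$, and that the fields they generate have nearly the largest differents allowed by their degrees.

\textbf{Part 2} draws the global consequences. The main new tool is a lower bound for the Mahler measure which grows with the number of blocks of imprimitivity.

\begin{theorem}\label{introblocks}
Suppose a Galois orbit $\Sigma$ of irrational zeros of $P_n$ is partitioned into $m$ blocks of size $b$ which are permuted by the Galois group. Then its Mahler measure satisfies
\[\log_2M(\Sigma)\geq\frac{m}{16}\left(5\log_2b-36\right).\]
\end{theorem}

Since the Mahler measure of $P_n$ is at most $2^{n/2}$, there is room for one large block, but not for two. Small blocks are excluded by the theorem of Amoroso and David \cite{ad} on Lehmer's problem in higher dimensions. The idea that this theorem forces numbers of small height to have large Galois closures is theirs as well. We use it to show that every orbit on $k$-tuples of distinct zeros is nearly as large as it can be, and this singles out $A_d$ and $S_d$ among the primitive groups of degree $d$.

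Comparing the $p$-adic and archimedean sizes of a discriminant or resultant is a classical way to bound Mahler measures from below, see Dobrowolski \cite{dob}, and Borwein, Dobrowolski, and Mossinghoff \cite{bdm} for odd coefficients and $p=2$. In our case, the large different turns this comparison into a bound by a power of the degree.

\subsection{Organization of the paper}
Section 2 sets up the polynomials and states the main theorem, from which Section 3 deduces the multiplicative relations among the zeros. Section 4 contains the $2$-adic calculations. In Section 5, we prove Theorem \ref{introblocks} and, as a preliminary step, that the Galois group is transitive. Section 6 shows that it is primitive, and Section 7 identifies it.

\subsection{Outlook}
Two cases are left open: the range $4\leq n<n_0$, and the choice between $A_d$ and $S_d$ for general signs. It would also be good to understand the local picture more conceptually. The numbers $3\cdot2^{s-2}$ are the degrees of Gross's quasi-canonical liftings \cite{gross} of the formal group of height two in characteristic $2$, which suggests a link between the zeros of $P_n$ and Lubin--Tate space. We neither prove nor use such a link.

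\part{The zeros of $P_n$ over $\Q_2$}

\section{The Rudin--Shapiro polynomials of a sign sequence}

From now on, we allow arbitrary signs, and put $N:=2^n$.

\begin{definition}
Given signs $\epsilon_0,\epsilon_1,\dots$, put $w_k=w_k(z):=\epsilon_kz^{2^k}$. Let $P_{-1}=P_0=Q_0=1$, and for $k\geq0$,
\[P_{k+1}:=P_k+w_kQ_k,\qquad Q_{k+1}:=P_k-w_kQ_k.\]
Let $\RS_n$ be the set of all polynomials $P_n$ obtained in this way. The \textbf{classical case} is the one in which all $\epsilon_k$ are $1$.
\end{definition}

Changing $\epsilon_{n-1}$ shows that $Q_n\in\RS_n$.

\begin{lemma}\label{basic}
Let $n\geq1$ and $k\geq0$.
\begin{enumerate}
\item[(a)] We have $Q_k=2P_{k-1}-P_k$, and hence
\[(P_{k+1},P_k)=(P_k,P_{k-1})\begin{pmatrix}1-w_k&1\\2w_k&0\end{pmatrix}.\]
\item[(b)] We have $P_n(z)=R(z^2)+\epsilon_0zR(-z^2)$, where $R\in\RS_{n-1}$ belongs to the signs $\epsilon_1,\epsilon_2,\dots$.
\item[(c)] We have $z^{N-1}P_n(1/z)=\pm Q_n(-z)$.
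\item[(d)] When $n$ is odd, $P_n$ vanishes at $1$ or at $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), add the two defining equations. By induction,
\[P_n=\sum_{x\in\{0,1\}^n}(-1)^{x_0x_1+\cdots+x_{n-2}x_{n-1}}w_0^{x_0}\cdots w_{n-1}^{x_{n-1}},\]
and $Q_n$ is the same sum with an extra factor $(-1)^{x_{n-1}}$. Splitting the sum according to $x_0$ gives (b). Replacing each $x_i$ by $1-x_i$ changes the exponent of $-1$ by $n-1+x_0+x_{n-1}$ modulo $2$, which gives (c). For $z\in\C$, (b) implies
\begin{equation}\label{parallelogram}
|P_n(z)|^2+|P_n(-z)|^2=2|R(z^2)|^2+2|z|^2|R(-z^2)|^2.
\end{equation}
Thus $P_n(1)^2+P_n(-1)^2=2^{n+1}$ by induction. If a power of $4$ is a sum of two squares, one of them is zero, whence (d).
\end{proof}

\begin{notation}
Let $n\geq2$. We denote by $\Omega\subset\overline{\Q}$ the set of zeros of $P_n$ other than $\pm1$. These are algebraic units, and Proposition \ref{polygon} will show that there are $d$ of them. Let $G$ be the Galois group of $P_n$ over $\Q$, regarded as a permutation group on $\Omega$.

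We fix embeddings of $\overline{\Q}$ into $\C$ and into $\overline{\Q}_2$, and let $v$ be the valuation with $v(2)=1$. We write $\lg$ for the real logarithm with base $2$. For $\Sigma\subset\Omega$, put $M(\Sigma):=\prod_{\alpha\in\Sigma}\max(1,|\alpha|)$. The phrase ``for large $n$'' always refers to a threshold independent of the signs.
\end{notation}

The Mahler measure of a polynomial is at most its $L^2$-norm on the unit circle, so that
\begin{equation}\label{landau}
\lg M(\Omega)\leq\frac n2.
\end{equation}

In this notation, Theorem \ref{intro} reads as follows. Note that $P_n$ and $Q_n$ have the same splitting field by Lemma \ref{basic}(c).

\begin{theorem}\label{main}
For large $n$, the group $G$ contains $A_d$. In the classical case, it equals $S_d$.
\end{theorem}

\section{Multiplicative relations among the zeros}

Before proving Theorem \ref{main}, we record what it says about the zeros. The later sections do not depend on this one.

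\begin{corollary}
For large $n$, the following hold.
\begin{enumerate}
\item If $\prod_{\alpha\in\Omega}\alpha^{a_\alpha}=1$ with $a_\alpha\in\Z$, then all $a_\alpha$ are equal.
\item Two zeros of $P_n$ with the same absolute value are equal or complex conjugate.
\item No element of $\Omega$ is expressible by radicals, and the field it generates has no proper subfield other than $\Q$.
\end{enumerate}
\end{corollary}

\begin{proof}
The relations span a $G$-stable subspace of $\Q^\Omega$. It contains the constant vectors, since the product of all zeros is $\pm1$. It is not the whole space, since otherwise the zeros would be roots of unity and $G$ would be abelian. As $G$ is doubly transitive, the quotient of $\Q^\Omega$ by the constants is irreducible. This proves (1). For (2), apply (1) to the relations $\alpha\overline{\alpha}=\beta\overline{\beta}$ and $\alpha\overline{\alpha}=1$. Statement (3) holds because $G$ is primitive and not solvable.
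\end{proof}

\section{The ramification at $2$}

\subsection{The Newton polygon}
We follow valuations through the matrix product of Lemma \ref{basic}(a) one factor at a time, checking at each step that a single term dominates. This is the technique of valuation matrices, cf.\ Sprung \cite[Sections 4 and 8]{sprung}, where it is applied to products of the same shape. We phrase it in terms of the ratio of the two entries of the vector.

\begin{definition}
For $s\geq2$, put $e_s:=3\cdot2^{s-2}$. The zeros \textbf{of level $s$} are the elements of
\[\Omega_s:=\{\alpha\in\Omega: v(1-\alpha)=1/e_s\}.\]
\end{definition}

\begin{proposition}\label{polygon}
Let $n\geq1$. All zeros of $P_n$ are simple. They consist of one of $\pm1$ if $n$ is odd, and of $e_s$ zeros of level $s$ for each $s\equiv n\pmod2$ with $2\leq s\leq n$. The zeros of a given level are conjugate over $\Q_2$. For each such zero $\alpha$, the field $\Q_2(\alpha)$ is totally ramified with uniformizer $1-\alpha$.
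\end{proposition}

\begin{proof}
Put $e_1:=1$. Take $z\in\overline{\Q}_2$ so that $t:=v(1-z)$ satisfies $1/e_{s+1}<t<1/e_s$ for some $s\geq1$. The ratios $x_k:=P_k(z)/P_{k-1}(z)$ obey
\[x_1=1+w_0,\qquad x_{k+1}=(1-w_k)+\frac{2w_k}{x_k}.\]
Since $1\pm w_k\equiv(1-z)^{2^k}\pmod2$, we have $v(1\pm w_k)=2^kt$ when $2^kt<1$, and $v(1\pm w_k)\geq1$ otherwise. In particular $v(x_1)=t$.

For $k\geq1$, the inequality $2^kt<1-2^{k-1}t$ is equivalent to $t<1/e_{k+1}$. So for $k<s$ the first summand dominates, and $v(x_k)=2^{k-1}t$ for $1\leq k\leq s$. For $k=s$, the second summand dominates, so $v(x_{s+1})=1-v(x_s)\in(0,1)$. For $k>s$, we have $2^kt>1$, so the second summand keeps dominating. Thus $v(x_k)+v(x_{k+1})=1$ for all $k\geq s$. Adding up,
\[v(P_n(z))=(2^r-1)t+\frac{n-r}{2},\]
where $r$ is the largest integer with $r\leq\min(s,n)$ and $r\equiv n\pmod2$.

On the other hand, $v(P_n(z))=\sum_\alpha\min(t,v(1-\alpha))$ for all but finitely many $t$, the sum being over the zeros with multiplicity. Comparing slopes, exactly $2^r-1$ zeros satisfy $v(1-\alpha)>t$. Hence there are $2^s-2^{s-2}=e_s$ zeros of each level $s$ in the statement. The only other zero occurs for odd $n$, and is $\pm1$ by Lemma \ref{basic}(d). Finally, an element of valuation $1/e_s$ generates a field whose ramification index is divisible by $e_s$, so it has at least $e_s$ distinct conjugates. This gives the remaining assertions.
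\end{proof}

A root of unity $\zeta\neq1$ has $v(1-\zeta)=2^{1-j}$ if its order is $2^j$, and $v(1-\zeta)=0$ otherwise. So no element of $\Omega$ is a root of unity.

\subsection{An expansion in two variables}

\begin{definition}
Put $\Delta_k(u,z):=P_k(u)P_{k-1}(z)-P_{k-1}(u)P_k(z)$.
\end{definition}

For $\alpha\in\Omega$, this becomes
\begin{equation}\label{atzero}
\Delta_n(\alpha,z)=-P_{n-1}(\alpha)P_n(z).
\end{equation}

\begin{lemma}[Expansion Lemma]\label{expansion}
For suitable signs,
\[\Delta_n(u,z)=\sum_{k=0}^{n-1}\pm2^{n-1-k}u^{N-2^{k+1}}\left(u^{2^k}-z^{2^k}\right)P_k(u)Q_k(z).\]
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(a), $Q_k(u)P_k(z)-P_k(u)Q_k(z)=-2\Delta_k$. Therefore
\begin{align*}
\Delta_{k+1}&=w_k(u)Q_k(u)P_k(z)-w_k(z)P_k(u)Q_k(z)\\
&=-2w_k(u)\Delta_k+(w_k(u)-w_k(z))P_k(u)Q_k(z).
\end{align*}
Now use induction, starting from $\Delta_0=0$.
\end{proof}

\begin{corollary}\label{consequences}
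Let $\alpha\in\Omega$.
\begin{enumerate}
\item[(a)] We have $P_{n-1}(\alpha)P_n(-\alpha)=\pm2^n\alpha^{N-1}$.
\item[(b)] We have $P_{n-1}(\alpha)P_n'(\alpha)\in2^{n-1}\Z[\alpha]$.
\item[(c)] If $\alpha^8=\beta^8$ for some $\beta\in\Omega$ different from $\alpha$, then $[\Q(\alpha):\Q]\leq24$.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine \eqref{atzero} with the Expansion Lemma. At $z=-\alpha$, only the term $k=0$ survives, giving (a). Differentiating at $z=\alpha$ gives (b).

For (c), write $\beta=\zeta\alpha$. Then $\alpha$ is a zero of
\[u^{4-N}\Delta_n(u,\zeta u)=\sum_{k=0}^{\min(2,n-1)}\pm2^{n-1-k}\left(1-\zeta^{2^k}\right)u^{4-2^k}P_k(u)Q_k(\zeta u).\]
This is a polynomial of degree at most $6$ over the field $\Q(\zeta)$, which has degree at most $4$. It is non-zero, since the term $k=0$ is non-zero and the non-zero terms vanish to different orders at $u=0$.
\end{proof}

\subsection{The different}

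\begin{proposition}\label{different}
For $\alpha\in\Omega_s$, the different of $\Q_2(\alpha)/\Q_2$ has valuation greater than $s-2$.
\end{proposition}

\begin{proof}
Write $P_n=f_sg_s$, where $f_s$ is the minimal polynomial of $\alpha$ over $\Q_2$. The different is generated by $f_s'(\alpha)$.

We apply Proposition \ref{polygon} to $P_{n-1}$ and to $P_n$. Each of $P_{n-1}$ and $g_s$ has zeros in $(n-s)/2$ levels above $s$, and each such level contributes $1$ to the valuation at $\alpha$. They have respectively $2^{s-1}-1$ and $2^{s-2}-1$ further zeros, each of which contributes $1/e_s$. So
\[v(P_{n-1}(\alpha))+v(g_s(\alpha))=n-s+1-\frac{2}{e_s}.\]
By Corollary \ref{consequences}(b), $v(f_s'(\alpha))\geq s-2+2/e_s$.
\end{proof}

A large different makes the conjugates of $\alpha$ almost stable under multiplication by eighth roots of unity. We need this over any subfield of small degree.

\begin{lemma}[Main Lemma]\label{mainlemma}
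Let $\alpha\in\Omega_s$, and let $E\subset\Q_2(\alpha)$ be a subfield of degree at most $m$ over $\Q_2$. Then
\[\sum_\beta v(\alpha^8-\beta^8)\geq8(s-\lg m-6),\]
where $\beta$ runs over the conjugates of $\alpha$ over $E$ other than $\alpha$.
\end{lemma}

\begin{proof}
Let $f=\sum a_iz^i$ be the minimal polynomial of $\alpha$ over $E$, and put $\delta:=v(f'(\alpha))$. This is the valuation of the different of $\Q_2(\alpha)/E$. The different of $E/\Q_2$ has valuation less than $1+v([E:\Q_2])\leq1+\lg m$, see \cite[III, \S6]{serre}. Hence Proposition \ref{different} gives
\[\delta\geq s-\lg m-3.\]

Write $f'(z)=\sum_{i<\deg f}c_i(z-1)^i$ with $c_i\in E$. At $z=\alpha$, the non-zero terms have distinct valuations, so each of them has valuation at least $\delta$. Thus $v(c_i)\geq\delta-1$ for all $i$, and consequently $v(ia_i)\geq\delta-1$ for all $i$. In particular $v(a_i)\geq\delta-3$ when $8\nmid i$. For $\zeta^8=1$, it follows that
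\[v(f(\zeta\alpha))=v\left(\sum_ia_i(\zeta^i-1)\alpha^i\right)\geq\delta-3.\]
Now
\[\prod_\beta(\alpha^8-\beta^8)=\pm f'(\alpha)\prod_{\zeta^8=1,\ \zeta\neq1}\frac{f(\zeta\alpha)}{(\zeta-1)\alpha},\]
and the product of the $\zeta-1$ is $\pm8$. So the valuation of the left side is at least $\delta+7(\delta-3)-3=8(\delta-3)$.
\end{proof}

\subsection{Ratios and products of two zeros}

\begin{lemma}\label{torsion}
Let $\alpha\in\Omega_n$, and let $\beta\in\Omega$ be different from $\alpha$. Then neither $\beta/\alpha$ nor $\alpha\beta$ is a root of unity.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(c), $Q_n(-1/\beta)=0$. So it suffices to show for every root of unity $\zeta$ that $Q_n(\zeta\alpha)\neq0$, and that $P_n(\zeta\alpha)\neq0$ when $\zeta\neq1$. For $\zeta=1$, we have $Q_n(\alpha)=2P_{n-1}(\alpha)\neq0$ by Corollary \ref{consequences}(a).

Suppose then that $\zeta\neq1$ and that $z:=\zeta\alpha$ is a zero of $P_n$ or of $Q_n$. Put $t:=1/e_n$. Proposition \ref{polygon} gives $v(1-z)\geq t$, so $v(1-\zeta)\geq t$. Hence $\zeta$ has order $2^j$ with $1\leq j\leq n$. It follows that $v(1-\zeta)>t$ and $v(1-z)=t$.

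For $k\leq n-1$, all zeros of $P_k$ and $Q_k$ are closer to $1$ than $\alpha$ and $z$ are. So $P_k$ and $Q_k$ have valuation $(2^k-1)t$ at both points. Consider the term with $k=n-1-i$ in the expansion of $\Delta_n(\alpha,z)$. It vanishes when $i<n-j$. Otherwise, its valuation is
\[i+2^{k+1-j}+2(2^k-1)t=\phi(i)-2t,\qquad\text{where }\phi(i):=i+\left(2^{n-j}+\tfrac43\right)2^{-i}.\]
The function $\phi$ is convex, and $\phi(i)\neq\phi(i+1)$ because $2^{n-j}+\frac43$ is not an integer. So one term dominates, and
\[v(\Delta_n(\alpha,z))=\min_{n-j\leq i\leq n-1}\phi(i)-2t.\]
In particular $P_n(z)\neq0$, by \eqref{atzero}.

Thus $Q_n(z)=0$, i.e.\ $P_n(z)=2P_{n-1}(z)$. Now \eqref{atzero} gives
\[v(\Delta_n(\alpha,z))=1+2(2^{n-1}-1)t=\tfrac73-2t.\]
But when $j=n$, the minimum of $\phi$ is at most $\phi(1)=\frac{13}6$. When $j<n$, only $i\geq1$ occur, and $\phi(i)\geq i+\frac{10}{3}2^{-i}\geq\frac83$. In neither case is the minimum $\frac73$.
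\end{proof}

\part{The Galois group over $\Q$}

\section{The Mahler measure of a Galois orbit}

By Proposition \ref{polygon}, a $G$-orbit $\Sigma\subset\Omega$ is a union of sets $\Omega_s$. We call the largest $s$ that occurs the \textbf{top level} of $\Sigma$. It satisfies
\begin{equation}\label{size}
\tfrac34\cdot2^s=e_s\leq|\Sigma|\leq2^s-1.
\end{equation}

\subsection{The lower bound}
We prove Theorem \ref{introblocks}, for arbitrary signs.

\begin{proposition}[Block Inequality]\label{blocks}
Suppose the $G$-orbit $\Sigma$ is partitioned into $m$ blocks of size $b$ which are permuted by $G$. Then
\[\lg M(\Sigma)\geq\frac{m}{16}(5\lg b-36).\]
\end{proposition}

\begin{proof}
We may assume $b\geq64$, since the right side is negative otherwise. Put
\[\Pi:=\prod_B\ \prod_{\alpha,\beta\in B,\ \alpha\neq\beta}(\alpha^8-\beta^8),\]
where $B$ runs over the blocks. This is a rational integer, and it is non-zero by Corollary \ref{consequences}(c). The inner product is, up to sign, the square of a Vandermonde determinant. By Hadamard's inequality (cf.\ \cite{mahler}), its absolute value is at most $b^bM(B)^{16(b-1)}$. So
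\[v(\Pi)\leq\lg|\Pi|\leq mb\lg b+16b\lg M(\Sigma).\]

Let $s$ be the top level of $\Sigma$, let $\alpha\in\Omega_s$, and let $B$ be the block of $\alpha$. The stabilizer of $B$ in $\Gal(\overline{\Q}_2/\Q_2)$ has index at most $m$ and contains the stabilizer of $\alpha$. Its fixed field $E$ is thus a subfield of $\Q_2(\alpha)$ of degree at most $m$, and all conjugates of $\alpha$ over $E$ lie in $B$. Since $mb<2^s$, the Main Lemma \ref{mainlemma} gives
\[\sum_{\beta\in B,\ \beta\neq\alpha}v(\alpha^8-\beta^8)\geq8(\lg b-6).\]
By \eqref{size}, there are at least $\frac34mb$ such $\alpha$, and the remaining factors of $\Pi$ are integral. So $v(\Pi)\geq6mb(\lg b-6)$. Comparing the two bounds gives the result.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{notsmall}
For $\alpha\in\Omega$, we have $|P_n(-\alpha)|\geq\frac23\max(1,|\alpha|)^{N-1}$.
\end{lemma}

\begin{proof}
For $P\in\RS_k$, put $S_P(z):=|P(z)|^2+|P(-z)|^2$. We claim that $S_P(z)\geq\frac89$ for $|z|\leq\frac12$, and that $S_P(z)\geq\frac49$ for $|z|\leq1$. This is clear for $k=0$, so let $k\geq1$, and let $R$ be as in \eqref{parallelogram}.

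For $|z|\leq\frac12$, we have $|R(z^2)|\geq1-\frac14-\frac1{16}-\cdots=\frac23$, which gives the first claim. For $|z|\leq1$, \eqref{parallelogram} gives $S_P(z)\geq2|z|^2S_R(z^2)$. This is at least $\frac12\cdot\frac89$ when $\frac14\leq|z|^2\leq\frac12$, and is at least $\frac49$ by induction when $|z|^2\geq\frac12$.

This proves the lemma for $|\alpha|\leq1$. For $|\alpha|>1$, apply the claim at $1/\alpha$ to $z^{N-1}P_n(1/z)=\pm Q_n(-z)$.
\end{proof}

\begin{proposition}\label{upper}
A $G$-orbit $\Sigma$ with top level $s$ satisfies
\[\tfrac38\leq\lg M(\Sigma)\leq(n+1)2^{s-n}.\]
\end{proposition}

\begin{proof}
By Corollary \ref{consequences}(a), the integer $\prod_{\alpha\in\Sigma}P_n(-\alpha)$ divides $2^{n|\Sigma|}$. Lemma \ref{notsmall} then gives $(N-1)\lg M(\Sigma)\leq(n+1)|\Sigma|$, and the upper bound follows from \eqref{size}.

For $\alpha\in\Sigma$, we have $2^sv(1-\alpha)>1$. Hence $v(1\pm\alpha^{2^s})\geq1$, so the non-zero integer $\prod_{\alpha\in\Sigma}(1-\alpha^{2^{s+1}})$ is divisible by $4^{|\Sigma|}$. Its absolute value is at most $2^{|\Sigma|}M(\Sigma)^{2^{s+1}}$. Thus $\lg M(\Sigma)\geq|\Sigma|/2^{s+1}\geq\frac38$.
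\end{proof}

\begin{corollary}\label{transitive}
For $n\geq56$, the group $G$ is transitive on $\Omega$.
\end{corollary}

\begin{proof}
If not, some orbit $\Sigma$ has top level $s\leq n-2$. The Block Inequality with $m=1$ and $b=|\Sigma|>2^{s-1}$, together with Proposition \ref{upper}, gives
\[5s-41\leq16(n+1)2^{s-n}\qquad\text{and}\qquad2^{n-s}\leq\tfrac83(n+1).\]
When $s=n-2$, the first inequality says $n\leq55$. When $s\leq n-4$, it implies $n-s\geq(4n-42)/5$, which contradicts the second for $n\geq56$.
\end{proof}

\section{The orbits on tuples of zeros}

From now on $n\geq56$. Denote by $h$ the absolute logarithmic Weil height. By Corollary \ref{transitive} and \eqref{landau}, all elements of $\Omega$ have the same height, which is positive and at most $n/d$.

\begin{theorem}[Amoroso--David {\cite[Th\'eor\`eme 1.6]{ad}}]\label{AD}
For each $k\geq1$, there are positive constants $c(k)$ and $\kappa(k)$ with the following property. If $\alpha_1,\dots,\alpha_k$ are multiplicatively independent elements of a number field of degree $D$, then
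\[h(\alpha_1)\cdots h(\alpha_k)\geq\frac{c(k)}{D(\log3D)^{\kappa(k)}}.\]
\end{theorem}

\begin{corollary}\label{orbits}
Fix $k\geq1$ and $\eta>0$. For large $n$, the $G$-orbit of any multiplicatively independent tuple in $\Omega^k$ has at least $d^{k-\eta}$ elements.
\end{corollary}

\begin{proof}
The size of the orbit is the degree $D\leq d^k$ of the field generated by the tuple. Theorem \ref{AD} gives $D\geq c(k)(d/n)^k(\log3d^k)^{-\kappa(k)}$, and $n=O(\log d)$.
\end{proof}

\begin{lemma}\label{pairs}
Any two distinct elements $\alpha,\beta$ of $\Omega$ are multiplicatively independent.
\end{lemma}

\begin{proof}
Suppose $\alpha^a\beta^c=1$ with $(a,c)\neq(0,0)$. Taking heights gives $|a|=|c|$, so $\alpha\beta$ or $\beta/\alpha$ is a root of unity. By transitivity, we may assume $\alpha\in\Omega_n$. This contradicts Lemma \ref{torsion}.
\end{proof}

\begin{proposition}\label{primitive}
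For large $n$, the group $G$ is primitive.
\end{proposition}

\begin{proof}
Suppose $G$ preserves a partition of $\Omega$ into $m\geq2$ blocks of size $b\geq2$. The orbit of a pair of distinct zeros in one block has at most $db$ elements. By Corollary \ref{orbits} and Lemma \ref{pairs}, we get $b\geq d^{9/10}$, so $\lg b\geq\frac9{10}(n-1)$. Now \eqref{landau} and the Block Inequality give
\[\frac n2\geq\frac18\left(\frac92(n-1)-36\right),\]
which is false for large $n$.
\end{proof}

\section{The identification of the group}

\subsection{The case of arbitrary signs}
For a finite non-abelian simple group $T$, let $\rho(T)$ be the least degree of a non-trivial complex representation. We need the following standard consequence of the classification. Its proof is in Section \ref{tools}.

\begin{lemma}\label{smallclass}
There is an absolute constant $C\geq1$ so that every finite non-abelian simple group $T$ has an element $g\neq1$ with at most $\rho(T)^C$ images under $\mathrm{Aut}(T)$.
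\end{lemma}

\begin{proof}[Proof of the first assertion of Theorem \ref{main}]
Let $n$ be large.

\textit{Step 1: $G$ is almost simple.} For odd $n$, we have $d\equiv2\pmod4$, so $d$ is neither a prime nor a perfect power. For even $n$, the number $d$ is divisible by $3$, and is not a square since $d\equiv3\pmod4$. It is not of the form $a^j$ with odd $j\geq3$ either, since $2^n$ would then have the odd divisor $(a^j+1)/(a+1)>1$. In both cases, $4\nmid d$.

By the O'Nan--Scott theorem \cite{lps}, the degree of a primitive group which is not almost simple is a prime, a perfect power, or the order of a non-abelian simple group. Such an order is divisible by $4$. So Proposition \ref{primitive} shows that $T\subset G\subset\mathrm{Aut}(T)$ for a non-abelian simple group $T$.

Take $g\in T$ as in Lemma \ref{smallclass}. The image of a tuple $(\alpha_1,g\alpha_1,\dots,\alpha_k,g\alpha_k)$ under $\sigma\in G$ is determined by the $\sigma\alpha_i$ and by $\sigma g\sigma^{-1}$. Hence
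\begin{equation}\label{smallorbit}
|G\cdot(\alpha_1,g\alpha_1,\dots,\alpha_k,g\alpha_k)|\leq d^k\rho(T)^C.
\end{equation}
Put $\eta:=1/(4C)$. By Corollary \ref{orbits} and Lemma \ref{pairs}, every orbit on pairs of distinct zeros has at least $d^{2-\eta}$ elements. Applying \eqref{smallorbit} with $k=1$ to a point moved by $g$, we obtain
\[\rho(T)\geq d^{(1-\eta)/C}\geq d^{3\eta}.\]

\textit{Step 2: Any set of fewer than $d^\eta$ zeros in $\Omega$ is multiplicatively independent.} Let $L\subset\Z^\Omega$ be the lattice of multiplicative relations. Let $V\subset\R^\Omega$ be its orthogonal complement, and put $r:=\dim V$. Denote by $u_\alpha\in V$ the orthogonal projection of the basis vector belonging to $\alpha$. A set of zeros is multiplicatively independent exactly when the corresponding $u_\alpha$ are linearly independent. By Lemma \ref{pairs}, the $u_\alpha$ are distinct, so $G$ acts faithfully on $V$. Thus
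\[d^{3\eta}\leq\rho(T)\leq r\leq d.\]

The numbers $\langle u_\alpha,u_\beta\rangle$ are the entries of a symmetric idempotent matrix of trace $r$ which commutes with $G$. By transitivity,
\[\sum_\beta\langle u_\alpha,u_\beta\rangle^2=\langle u_\alpha,u_\alpha\rangle=\frac rd.\]
The summand is constant on the orbits of the stabilizer of $\alpha$. Each of these orbits other than $\{\alpha\}$ has at least $d^{1-\eta}$ elements. So for $\beta\neq\alpha$,
\[\frac{\langle u_\alpha,u_\beta\rangle^2}{\langle u_\alpha,u_\alpha\rangle^2}\leq\frac{d^\eta}{r}\leq d^{-2\eta}.\]
The Gram matrix of fewer than $d^\eta$ of the $u_\alpha$ is therefore strictly diagonally dominant, and hence invertible.

\textit{Step 3: $g$ moves a bounded number of points.} Fix an integer $k>C+1$, and suppose $g$ moves at least $3k$ points. A cycle of length $\ell\geq2$ contains $\lfloor\ell/2\rfloor\geq\ell/3$ disjoint pairs $\{\alpha,g\alpha\}$. So we can choose the $2k$ entries of the tuple in \eqref{smallorbit} to be distinct. By Step 2 and Corollary \ref{orbits}, its orbit has at least $d^{2k-1}$ elements. By \eqref{smallorbit} and $\rho(T)\leq d$, it has at most $d^{k+C}$. This is a contradiction.

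So $G$ is primitive and has a non-trivial element moving fewer than $3k$ points. By a theorem of Jordan \cite[\S3.3]{dm}, such a group contains the alternating group once its degree is large in terms of $k$.
\end{proof}

\subsection{The classical case}
It remains to find an odd permutation in $G$. The count of real zeros below is known (see \cite{bc,brillhart}). We include a proof for completeness.

\begin{lemma}\label{real}
In the classical case, $P_n$ has exactly one real zero for each $n\geq1$.
\end{lemma}

\begin{proof}
Let $R$ stand for $P$ or $Q$, and let $k\geq1$. For $0<u<1$, put $\psi_k(u):=uR_k(-u^2)/R_k(u^2)$. As long as $R_k$ and $R_{k+1}$ do not vanish on $(0,1)$, Lemma \ref{basic}(b) gives
\[R_{k+1}(\pm u)=R_k(u^2)(1\pm\psi_k(u)),\qquad\psi_{k+1}(u)=u\,\frac{1-\psi_k(u^2)}{1+\psi_k(u^2)}.\]
For $R=P$, we have $0<\psi_1<1$. By induction, $0<\psi_k<1$ for all $k$, and no $P_k$ has a zero in $(-1,1)$.

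For $R=Q$, we claim the following for odd $k$. The polynomial $Q_k$ has no zero in $(-1,1)$, and there is a $u_k\in(0,1)$ so that $0<\psi_k<1$ on $(0,u_k)$, while $\psi_k$ increases strictly from $1$ to $\infty$ on $[u_k,1)$. This holds for $k=1$, where $\psi_1=u(1+u^2)/(1-u^2)$.

Assume it for $k$. Then $-u_k$ is the only zero of $Q_{k+1}$ in $(-1,1)$. Further, $0<\psi_{k+1}<1$ on $(0,u_k^{1/2})$, after which $\psi_{k+1}$ decreases strictly from $0$ towards $-1$. So $Q_{k+2}$ has no zero in $(-1,1)$. Also $0<\psi_{k+2}<1$ on $(0,u_k^{1/4}]$, after which $\psi_{k+2}$ increases strictly to $\infty$. This proves the claim.

By Lemma \ref{basic}(c), $P_n$ thus has one real zero with $|z|>1$ when $n$ is even, and none when $n$ is odd. By Proposition \ref{polygon}, it has no zero at $\pm1$ when $n$ is even, and exactly one when $n$ is odd.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{main}]
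The zeros of $P_n$ are simple. So by Lemma \ref{real}, complex conjugation acts on $\Omega$ as a product of $2^{n-1}-1$ disjoint transpositions. This is an odd permutation.
\end{proof}

\subsection{Small classes in simple groups}\label{tools}

\begin{proof}[Proof of Lemma \ref{smallclass}]
Since $\rho(T)\geq2$, we may ignore finitely many groups. For $T=A_m$ with $m\geq7$, we have $\rho(T)=m-1$, and a $3$-cycle has fewer than $m^3$ images.

Let $T$ be of Lie type over $\mathbb{F}_q$, where the underlying algebraic group has rank $\ell$. The bounds of Landazuri and Seitz \cite{ls} imply $\rho(T)\geq q^{c\ell}$ for an absolute constant $c>0$. The outer automorphism group has order $O(\ell\log q)$. So it suffices to find a non-trivial conjugacy class of size $q^{O(\ell)}$.

For $\ell\leq8$, any class will do, since $|T|=q^{O(1)}$. Otherwise $T$ is the central quotient of a classical group of matrices of size $a\leq2\ell+1$ over a field with at most $q^2$ elements. A long root element $g$ of this group is non-central, and $g-1$ has rank at most $2$. There are at most $q^{8a}$ matrices of rank at most $2$, which bounds the class of $g$.
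\end{proof}

\end{document}
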